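# Absolutely continuous spectrum for small cancellation groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\lambda>0$ such that simple random walk on every $C'(\lambda)$ small cancellation group has purely absolutely continuous spectrum. The spectrum is an interval. The spectral density is analytic inside it, vanishes like a square root at its ends, and agrees with the Kesten–McKay density up to an error exponentially small in the girth. This applies to surface groups of large genus, to generic finitely presented groups, and to regular hyperbolic tilings with large faces.

Abért, Glasner and Virág showed that Serre's criterion for absolute continuity is met only by the tree. Our criterion allows a positive density of cycles.

## 1. Introduction

Throughout, $G$ is an infinite connected vertex-transitive graph of degree $d\ge3$, and $q=d-1$. We write $M$ for the operator of simple random walk on $\ell^2(G)$, and $\mu_G$ for its spectral measure at a vertex. For the regular tree, Kesten [11] found that $\mu_{T_d}$ has density

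$$\frac d{2\pi}\,\frac{\sqrt{\rho(T_d)^2-t^2}}{1-t^2},\qquad \rho(T_d)=\frac{2\sqrt q}{d}.$$

Abért, Glasner and Virág [1] asked how cycles affect this picture. They proved that any positive density of cycles pushes the spectrum outside $[-\rho(T_d),\rho(T_d)]$. We ask whether the spectrum stays absolutely continuous.

In general it does not: lamplighter groups can have pure point spectrum [9]. Absolute continuity is known when the Green function can be computed, as for abelian groups, free groups and various free products [18], and for trees of finite cone type [10]. General methods give much less, namely control of atoms or logarithmic continuity estimates [4, 5].

For hyperbolic groups, Gouëzel and Lalley [8] and Gouëzel [7] determined the behaviour of the Green function at the top of the spectrum. To our knowledge, it was not known whether the standard Cayley graph of any closed hyperbolic surface group has an absolutely continuous component.

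### 1.1. The shape of the spectral measure

A **$C'(\lambda)$ graph** is a simple graph with a nonempty set of simple cycles, called **faces**, such that:

- gluing a disc to every face gives a simply connected complex;
- every face $F$ has length $|F|\ge1/\lambda$;
- a path contained in $F$ and in another face has length less than $\lambda|F|$.

**Theorem 1.** *There are absolute constants $\lambda,c>0$ with the following property. Let $G$ be a vertex-transitive $C'(\lambda)$ graph of degree $d\ge3$ whose shortest face has length $\ell$. Then $M$ has purely absolutely continuous spectrum, equal to an interval $[a,b]$, and $\mu_G$ has density*

$$h(t)\cdot\frac d{2\pi}\,\frac{\sqrt{(t-a)(b-t)}}{1-t^2}. \tag{1}$$

*The function $h$ is real analytic on $[a,b]$, and*

$$|a+\rho(T_d)|,\quad |b-\rho(T_d)|,\quad \sup|h-1|\ \le\ q^{-c\ell}.$$

The faces may have unbounded lengths, so $G$ need not be hyperbolic. For small cancellation groups with long relators, Champetier showed that the spectral radius approaches that of the tree (see [14]). Theorem 1 describes the whole measure.

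**Corollary 2.** *The conclusion of Theorem 1 holds for:*

1. *the Cayley graph of any $C'(\lambda)$ presentation on $m\ge2$ generators with finitely or infinitely many relators, all of length at least $1/\lambda$;*
2. *the standard Cayley graph of a closed orientable surface group of genus greater than $1/(4\lambda)$;*
3. *with probability tending to $1$, the Cayley graph of a random group on $m\ge2$ generators with a fixed number of relators, or at density less than $\lambda/2$;*
4. *the regular tiling of the hyperbolic plane by $p$-gons, $d$ at each vertex, for $p>1/\lambda$ and any $d\ge3$.*

In the first case the faces are the cycles labelled by relators. In the second and fourth, two faces share at most one edge. The random groups in the third case satisfy $C'(\lambda)$ with probability tending to $1$ [14].

### 1.2. Graph limits and Serre's theorem

Let $(G_n)$ be finite $d$-regular graphs in which primitive cyclically reduced cycles of length $k$ have limiting density $\gamma'_k$. Serre [16] proved that the limiting eigenvalue distribution is absolutely continuous if $\sum_k\gamma'_kq^{-k/2}<\infty$. By [1], this hypothesis forces every $\gamma'_k$ to vanish, so the limit is always $\mu_{T_d}$.

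Eigenvalue distributions converge under Benjamini–Schramm convergence [1]. Theorem 1 therefore gives a criterion that applies to other limits.

**Corollary 3.** *If $(G_n)$ converges in the Benjamini–Schramm sense to a graph $G$ as in Theorem 1, then its eigenvalue distributions converge to the absolutely continuous measure (1). This measure is not $\mu_{T_d}$.*

The last assertion holds because $G$ has more closed walks of length $\ell$ than the tree. Examples come from finite quotients of a surface group of large genus.

### 1.3. The basic method

On the tree, the Green function of the adjacency operator at $z$ is $g\,\zeta^{\operatorname{dist}(x,y)}$, where

$$g=\frac{\zeta}{1-\zeta^2},\qquad z=\frac1\zeta+q\zeta .$$

The spectrum corresponds to the circle $|\zeta|=q^{-1/2}$. On another graph one can expand in the same variable, summing over nonbacktracking walks. By [1], this series diverges before the circle is reached.

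We instead prescribe the true diagonal value $g$, define $\zeta$ by the first formula, and treat $z$ as unknown. If a set $W$ separates $x$ from $y$, a Schur complement expresses the Green function at $(x,y)$ through its values on $W$. This gives a closed nonlinear system in which $z$ does not appear.

When the separators are thin, the system is dominated by a sum over self-avoiding paths, and we can solve it in the larger disc $|\zeta|<q^{-1/4}$. Then $z$ is a small holomorphic perturbation of $1/\zeta+q\zeta$ across the critical circle, and (1) follows.

Taking $g$ as the independent variable is classical for free products [18]. Thin barriers are used by Gouëzel and Lalley [8] to estimate the positive Green function. Our separators are Wise's walls [17], and we study them through isoperimetry, as Ollivier and Wise do [15]. The path decomposition in Lemma 10 is familiar from the lace expansion.

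### 1.4. Open problems

Our constant $\lambda$ is effective but very small, so Theorem 1 does not reach low genus.

**Problem 1.** Is the spectrum purely absolutely continuous for the surface group of genus two?

**Problem 2.** Is there $\varepsilon>0$ such that every infinite $d$-regular unimodular random graph with spectral radius at most $\rho(T_d)+\varepsilon$ has some absolutely continuous spectrum?

We do not address the question in [1] of whether finite Ramanujan graphs have essentially logarithmic girth.

Section 2 introduces thin walls and the separator identities. Section 3 constructs thin walls in small cancellation graphs. Sections 4, 5 and 6 prove absolute continuity from thin walls alone, and can be read independently of Section 3.

## 2. Preliminaries

A **path** is always self-avoiding, and $|\gamma|$ is its number of edges. The distance between two edges is the least distance between their endpoints. Implicit constants are absolute; in particular they do not depend on $d$.

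### Thin walls

A **cut** is the set of edges between a vertex set and its complement. It **separates** vertices that lie on opposite sides. We fix the absolute constant $c_0>0$ of fact (C) in Section 3.

**Definition 4.** The graph $G$ has **$L$-thin walls** if there is a family of cuts, called **walls** and counted with multiplicity, such that:

- **(W1)** The girth is at least $2L$. Every edge lies in one or two walls. Two edges of the same wall are at distance at least $2L$.
- **(W2)** For every wall, every vertex $t$ and every $n\ge L$, at most $q^{n/32}$ paths of length $n$ lead from $t$ to an endpoint of an edge of the wall.
- **(W3)** Any two vertices $x,y$ are separated by at least $c_0\operatorname{dist}(x,y)$ walls.

Theorem 1 is the combination of the next two statements.

**Theorem 5.** *There is an absolute constant $L_0$ such that if $G$ is vertex-transitive and has $L$-thin walls with $L\ge L_0$, then the conclusion of Theorem 1 holds with $q^{-L/20}$ in place of $q^{-c\ell}$.*

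**Proposition 6.** *If $\lambda$ is below an absolute constant, then every $d$-regular $C'(\lambda)$ graph has $L$-thin walls with $L=\lfloor\ell/10\rfloor$.*

### The Green function

Let $A=dM$ and $\mathcal G_z=(z-A)^{-1}$. By transitivity, $\mathcal G_z(x,x)=g(z)$ does not depend on $x$. For large $|z|$ put

$$N_z(x,y)=\mathcal G_z(x,y)/g(z).$$

The Neumann series for $\mathcal G_z$ shows that $\|N_z-I\|\to0$ as $z\to\infty$, and that for large $|z|$

$$|N_z(x,y)|\le4\,(d/|z|)^{\operatorname{dist}(x,y)}. \tag{2}$$

For a symmetric kernel $N$ with diagonal $1$ and a vertex set $W$, define

$$R_W(x,y)=\sum_{k\ge1}(-1)^{k-1}\sum_{\substack{w_1,\dots,w_k\in W\\ w_i\ne w_{i+1}}}N(x,w_1)N(w_1,w_2)\cdots N(w_k,y). \tag{3}$$

This is the Neumann series for $N_{xW}(N_{WW})^{-1}N_{Wy}$.

The function $\kappa(\zeta)=\zeta/(1-\zeta^2)$ is injective on the unit disc. We write $\kappa^{-1}$ for its inverse.

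**Lemma 7 (Separator identities).** *Let $|z|$ be large, let $x,y\notin W$, and form $R_W$ from $N_z$.*

*(a) If $x$ and $y$ lie in different components of $G-W$, then $N_z(x,y)=R_W(x,y)$.*

*(b) If the edge $xy$ is a bridge of $G-W$, then*

$$N_z(x,y)=R_W(x,y)+s\,\kappa^{-1}(sg),\qquad s=\sqrt{(1-R_W(x,x))(1-R_W(y,y))},$$

*where the root is the one near $1$.*

*Proof.* By the Schur complement formula, the Green function of $G-W$ is $\mathcal G'=g\,(N_z-R_W)$. This gives (a).

In case (b), the inverse of the $2\times2$ block of $\mathcal G'$ on $\{x,y\}$ has off-diagonal entry $-1$, because the edge is the only route from $x$ to $y$. Hence

$$\mathcal G'(x,y)=\mathcal G'(x,x)\mathcal G'(y,y)-\mathcal G'(x,y)^2.$$

With $\xi=(N_z(x,y)-R_W(x,y))/s$, this reads $\kappa(\xi)=sg$. For large $|z|$ we have $|\xi|<1$, and the claim follows. ∎

## 3. Walls in small cancellation graphs

In this section $G$ is a $C'(\lambda)$ graph with $\lambda\le1/100$. Let $G'$ be obtained by subdividing each edge once. It is again a $C'(\lambda)$ graph, and its faces have even length.

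A **chain** is a sequence of edges $e_0,\dots,e_k$ of $G'$ in which $e_{i-1}$ and $e_i$ are opposite in some face $F_i$. Edges joined by a chain are **equivalent**. We use three known facts.

- **(A)** The complex obtained by filling the faces is contractible. A simple cycle of length $n$ bounds a disc diagram whose faces have total length at most $n/(1-6\lambda)$. This is classical small cancellation theory [12, 13, 14].
- **(B)** Each equivalence class is a cut of $G'$, and it meets each face in at most one pair of opposite edges (Wise [17]).
- **(C)** There is an absolute constant $c_0>0$ such that any two vertices of $G'$ at distance $n$ are separated by at least $c_0n$ classes (Arzhantseva and Osajda [2]).

For a finite set $\mathcal S$ of faces, let $\|\mathcal S\|$ be their total length. Let $\partial\mathcal S$ be the set of edges that lie in an odd number of them. We add edge sets modulo $2$.

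A finite edge set with even degrees is an edge-disjoint union of simple cycles. By (A) it equals $\partial\mathcal S$ for a unique finite $\mathcal S$, and

$$|\partial\mathcal S|\ge(1-6\lambda)\|\mathcal S\|. \tag{4}$$

So (4) holds for every finite $\mathcal S$, in both $G$ and $G'$. In particular, the girth of $G$ is at least $(1-6\lambda)\ell$.

### 3.1. Walls do not turn back

**Lemma 8 (Chains).** *Let $e_0,\dots,e_k$ be a shortest chain between two distinct edges of $G'$, with faces $F_1,\dots,F_k$. Let $e,e'$ be the edges of $G$ containing $e_0,e_k$. Then, with lengths measured in $G$,*

$$\operatorname{dist}(e,e')\ge\tfrac13\sum_i|F_i|-1 .$$

*Proof.* We work in $G'$. Given a finite set $\mathcal U$ of faces, call an edge **private** if it lies in exactly one of them.

Let $\mathcal S$ be a uniformly random subset of $\mathcal U$. Each edge of $\bigcup\mathcal U$ lies in $\partial\mathcal S$ with probability $1/2$. Averaging (4) shows that $\bigcup\mathcal U$ has at least $(1-6\lambda)\|\mathcal U\|$ edges. Since $m\le2(m-1)$ for $m\ge2$, we get:

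$$\text{at most }12\lambda\|\mathcal U\|\text{ pairs (face of }\mathcal U\text{, edge of that face) have a non-private edge.} \tag{5}$$

The faces $F_i$ are distinct by (B). Let $\sigma$ be a shortest path from an endpoint of $e_0$ to an endpoint of $e_k$. Start at the initial vertex of $\sigma$ and follow one side of each $F_i$ from $e_{i-1}$ to $e_i$. This gives arcs $\gamma_i\subset F_i$ of length $|F_i|/2-1$. After adding $e_k$ if necessary, $\sigma+\sum_i\gamma_i$ has even degrees, so it equals $\partial\mathcal S$ for some $\mathcal S$.

Put $\mathcal U=\mathcal S\cup\{F_1,\dots,F_k\}$. For $F\in\mathcal U$, define

$$D(F)=\begin{cases}\gamma_i&\text{if }F=F_i\notin\mathcal S,\\ F_i\setminus\gamma_i&\text{if }F=F_i\in\mathcal S,\\ F&\text{otherwise.}\end{cases}$$

Then $|D(F)|\ge|F|/2-1$. Every private edge of $D(F)$, except possibly $e_k$, belongs to $\sigma$. Using (5) and $|F|\ge1/\lambda$, we obtain

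$$|\sigma|\ge\big(\tfrac12-14\lambda\big)\|\mathcal U\|\ge\tfrac13\sum_i|F_i| .$$

Finally, $|\sigma|\le2\operatorname{dist}(e,e')+2$, and face lengths in $G'$ are twice those in $G$. ∎

### 3.2. Counting paths

Put $\tau=10^{-3}$. A face of length $k$ through a vertex $v$ is determined by any subpath of length $\lceil\lambda k\rceil$ starting at $v$. There are therefore at most $q^{\lambda k+2}\le q^{3\lambda k}$ such faces. If $\lambda$ is below an absolute constant, then for all $q\ge2$ and all $v$,

$$\sum_{F\ni v}q^{-\tau|F|/2}\le\tfrac\tau2\log2 . \tag{6}$$

**Lemma 9 (Few paths between two vertices).** *For $n\ge1$, at most $q^{4\tau n}$ paths of length $n$ join two given vertices of $G$.*

*Proof.* Fix a geodesic $\sigma$ between the two vertices. A path $\gamma$ of length $n$ between them is determined by the set $\mathcal S$ with $\partial\mathcal S=\gamma+\sigma$. By (4), $\|\mathcal S\|\le3n$.

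The union of $\sigma$ and the faces of $\mathcal S$ is connected. Otherwise some component would miss $\sigma$. Its boundary would be a nonempty edge set with even degrees contained in the path $\gamma$, which is impossible.

So $\mathcal S$ can be arranged as a forest, in which each face is attached to a vertex of $\sigma$ or to a vertex of its parent face. Give each face $F$ the weight $q^{-\tau|F|}$, and give a forest the product of these weights. Let $\Xi_r$ be the supremum over $v$ of the total weight of forests of depth at most $r$ attached at $v$. Then $\Xi_0=1$ and

$$\Xi_{r+1}\le\sup_v\prod_{F\ni v}\big(1+q^{-\tau|F|}\,\Xi_r^{|F|}\big).$$

By (6) and induction, $\Xi_r\le q^{\tau/2}$ for all $r$.

The possible sets $\mathcal S$ thus have total weight at most $q^{\tau(n+1)/2}\le q^{\tau n}$. Each has weight at least $q^{-3\tau n}$. ∎

*Proof of Proposition 6.* To each equivalence class associate the set of edges of $G$ with a half in that class. By Lemma 8, no edge has both halves in one class. So by (B) these sets are cuts of $G$, and we take them as walls.

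Property (W1) follows from (4) and Lemma 8. Property (W3) follows from (C).

For (W2), consider the edges of a wall that have an endpoint within distance $n$ of $t$, and fix one of them. By Lemma 8, each of the others is reached from it by a chain whose faces have total length at most $6n+3$. A chain is determined by its first edge and its faces. By (6), the number of such chains, including the trivial one, is at most

$$q^{\tau(6n+3)}\sum_{k\ge0}2^{-k}=2q^{\tau(6n+3)}.$$

Lemma 9 now bounds the number of paths in (W2) by $4q^{\tau(10n+3)}$. This is at most $q^{n/32}$ for $n\ge100$, and $L\ge100$ when $\lambda$ is small. ∎

## 4. Paths through a wall

From now on $G$ has $L$-thin walls, and $L$ is larger than a suitable absolute constant. Set

$$\theta=q^{-1/8},\qquad \delta=q^{-L/16},\qquad \alpha=q^{1/48}-1,$$

and define

$$f(n)=(1+\alpha n)^{-3},\qquad \phi(n)=\theta^nf(n).$$

Then $\phi(1)=q^{-3/16}$ and $\phi(n)\ge q^{-3n/16}$. Summing over paths $\gamma$ from $x$ to $y$, put

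$$\Psi(x,y)=\sum_\gamma\theta^{|\gamma|},\qquad \Phi(x,y)=\sum_\gamma\phi(|\gamma|)\le\Psi(x,y).$$

Call a vertex set **thin** if it consists of endpoints of edges of a single wall, with at most one endpoint taken from each edge.

Let $W$ be thin and let $t$ be a vertex. By (W1), at most one path of length less than $L$ leads from $t$ to $W$. By (W2), the longer paths have total $\theta$-weight at most $\sum_{n\ge L}q^{-3n/32}\le\delta$. Hence

$$\sum_{w\in W}\Psi(t,w)\le2,\qquad \sum_{\substack{w\in W\\ \operatorname{dist}(t,w)\ge L}}\Psi(t,w)\le\delta. \tag{7}$$

Single vertices are thin, so we also get

$$\phi(n)\le\Phi(x,y)\le\phi(n)+\delta\qquad\text{if }\operatorname{dist}(x,y)=n<L. \tag{8}$$

Let $j$ be the least positive integer with $j^2\alpha^3\ge640$. It is bounded by an absolute constant, and $j=1$ once $q$ exceeds an absolute constant.

**Lemma 10 (Convolution along a wall).** *For every thin set $W$ and all vertices $x,y$,*

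$$\sum_{\substack{w\in W\\ \operatorname{dist}(x,w),\ \operatorname{dist}(w,y)\,\ge\, j}}\Phi(x,w)\Phi(w,y)\le\tfrac14\,\Phi(x,y).$$

*Proof.* Take a path $\pi_1$ from $x$ to $w$ and a path $\pi_2$ from $w$ to $y$, both of length at least $j$. Let $t$ be the first vertex of $\pi_1$ that lies on $\pi_2$.

Following $\pi_1$ to $t$ and then $\pi_2$ to $y$ gives a path $\gamma$. The remaining pieces are two paths $\pi_1',\pi_2'$ between $t$ and $w$. The data $(\gamma,t,w,\pi_1',\pi_2')$ determine the original pair.

Let $m_t$ be the distance along $\gamma$ from $t$ to the nearer end. The longer of $\pi_1,\pi_2$ has length at least $|\gamma|/2$. The shorter has length at least $\max(j,m_t)$. Since $f$ is decreasing and $f(n/2)\le8f(n)$,

$$\phi(|\pi_1|)\,\phi(|\pi_2|)\le8\,\phi(|\gamma|)\,f(\max(j,m_t))\,\theta^{|\pi_1'|+|\pi_2'|}.$$

By (7), the sum of the last factor over $w,\pi_1',\pi_2'$ is at most $\sum_w\Psi(t,w)^2\le4$. Each value of $m_t$ occurs at most twice on $\gamma$, so

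$$\sum_{t\in\gamma}f(\max(j,m_t))\le\frac2{\alpha^3}\Big(\frac1{j^2}+\sum_{m\ge j}\frac1{m^3}\Big)\le\frac5{j^2\alpha^3}.$$

Summing over $\gamma$ gives the bound $160\,j^{-2}\alpha^{-3}\,\Phi(x,y)\le\frac14\Phi(x,y)$. ∎

## 5. Continuing the Green function

### 5.1. Choice of separators

We choose a thin set $W=W(x,y)$, containing neither $x$ nor $y$, for each unordered pair of distinct vertices. No invariance is required of this choice. There are three cases, depending on an absolute constant $n_0\ge2$ specified in the last one.

**Adjacent pairs.** Take a wall containing the edge $xy$. Let $W$ consist of one endpoint of each other edge of that wall. Then $xy$ is a bridge of $G-W$, and $W$ is at distance at least $2L$ from $x$ and $y$.

**Near pairs: $2\le\operatorname{dist}(x,y)\le n_0$.** Let $v$ be the neighbour of $x$ on a geodesic to $y$, and take a wall containing the edge $xv$. By (W1), the geodesic contains no other edge of this wall, so the wall separates $x$ from $y$.

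Let $W$ consist of $v$ and one endpoint of each other edge of the wall. Then $x$ and $y$ lie in different components of $G-W$. The set $W\setminus\{v\}$ is at distance at least $L$ from both.

**Far pairs: $\operatorname{dist}(x,y)>n_0$.** We take one endpoint of every edge of a wall separating $x$ from $y$, in such a way that $W$ is at distance at least $j$ from $x$ and $y$.

If $j=1$, any separating wall will do, since each edge has an endpoint outside $\{x,y\}$. If $j>1$, then $q$ and $j$ are bounded by absolute constants. So is the number of walls that come within distance $j$ of $x$ or $y$. By (W3), a sufficiently large absolute constant $n_0$ guarantees a separating wall that does not.

### 5.2. The fixed point

**Proposition 11 (Continuation).** *There are kernels $N^\zeta$, defined for $|\zeta|<q^{-1/4}$ and with entries holomorphic in $\zeta$, such that:*

*(i) $|N^\zeta(x,y)|\le\Phi(x,y)$ for all $x,y$;*

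*(ii) $N^\zeta(x,y)=\zeta+O(\delta)$ whenever $x$ and $y$ are adjacent;*

*(iii) $N_z=N^\zeta$ with $\zeta=\kappa^{-1}(g(z))$, for all large $|z|$.*

*Proof.* Let $\mathcal B$ be the set of symmetric complex kernels $N$ with diagonal $1$ and

$$\sup_{x\ne y}\frac{|N(x,y)|}{\Phi(x,y)}<1 .$$

This is the open unit ball of a weighted $\ell^\infty$ space. For $N\in\mathcal B$ and thin $W$, the series (3) converges absolutely. Indeed, by (7) its $k$-th term has absolute sum at most $4\delta^{k-1}$.

Define $\mathcal F_\zeta N$ to have diagonal $1$ and off-diagonal entries

$$(\mathcal F_\zeta N)(x,y)=\begin{cases}R_W(x,y)+s\,\kappa^{-1}\big(s\,\kappa(\zeta)\big)&\text{for adjacent pairs,}\\[2pt] R_W(x,y)&\text{for near and far pairs.}\end{cases}$$

Here $W=W(x,y)$, the kernel $R_W$ is formed from $N$, and $s$ is as in Lemma 7. We claim that there is an absolute constant $c_1>0$ with

$$|(\mathcal F_\zeta N)(x,y)|\le(1-c_1)\,\Phi(x,y)\qquad\text{for all }x\ne y. \tag{9}$$

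*Adjacent pairs.* By (7), the numbers $R_W(x,x)$, $R_W(y,y)$ and $R_W(x,y)$ are $O(\delta)$. So $s=1+O(\delta)$. The point $\kappa(\zeta)$ lies in $\kappa(\{|\zeta|\le2^{-1/4}\})$, which is a fixed compact subset of the domain of $\kappa^{-1}$. Thus the entry is well defined, and

$$(\mathcal F_\zeta N)(x,y)=\zeta+O(\delta). \tag{10}$$

Since $|\zeta|<q^{-1/4}\le2^{-1/16}\phi(1)$, this gives (9).

*Near pairs.* Let $n=\operatorname{dist}(x,y)$. By (7), the terms of (3) other than $N(x,v)N(v,y)$ have absolute sum $O(\delta)$. By (8),

$$|R_W(x,y)|\le\phi(1)\phi(n-1)+O(\delta).$$

For $n\ge2$ we have

$$\frac{\phi(1)\phi(n-1)}{\phi(n)}=\Big(1+\frac{\alpha^2(n-1)}{1+\alpha n}\Big)^{-3}\le\Big(1+\frac{\alpha^2}{1+2\alpha}\Big)^{-3}.$$

This is bounded away from $1$, because $\alpha\ge2^{1/48}-1$. Also $\phi(n)\ge q^{-3n_0/16}$, so $\delta/\phi(n)$ is as small as we wish when $L$ is large. This gives (9).

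*Far pairs.* In each term of (3), consecutive points of the sequence $x,w_1,\dots,w_k,y$ are at distance at least $j$. Every $w_i$ is also at distance at least $j$ from $x$. Summing over $w_1,\dots,w_k$ in turn and applying Lemma 10 each time, we get

$$|R_W(x,y)|\le\sum_{k\ge1}4^{-k}\,\Phi(x,y)=\tfrac13\Phi(x,y).$$

This proves (9).

The coordinates of $\mathcal F_\zeta N$ are holomorphic in $(\zeta,N)$, and they are uniformly bounded in the weighted norm. So $\mathcal F_\zeta$ is a holomorphic map from $\mathcal B$ into $(1-c_1)\overline{\mathcal B}$.

The Earle–Hamilton theorem [6] states that a holomorphic map sending a bounded domain in a Banach space strictly inside itself has a unique fixed point, to which all orbits converge. Let $N^\zeta$ be the fixed point of $\mathcal F_\zeta$. Its entries are pointwise limits of the entries of $\mathcal F_\zeta^{\,k}(I)$, which are holomorphic in $\zeta$ and uniformly bounded. They are holomorphic by Vitali's theorem. Parts (i) and (ii) follow from (9) and (10).

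For (iii), note that $\Phi(x,y)\ge q^{-3\operatorname{dist}(x,y)/16}$. By (2), $N_z\in\mathcal B$ for large $|z|$. Lemma 7 says that $N_z$ is fixed by $\mathcal F_\zeta$ for $\zeta=\kappa^{-1}(g(z))$. Uniqueness of the fixed point finishes the proof. ∎

## 6. The spectral measure

*Proof of Theorem 5.* Fix a vertex $o$. For large $|z|$, the $(o,o)$ entry of $(z-A)\mathcal G_z=I$ gives

$$z=\frac1{g(z)}+\sum_{y\sim o}N_z(o,y).$$

Write $z=\sqrt q\,w$ and $g(z)=\kappa(u/\sqrt q)$. By Proposition 11, this becomes

$$w=u+\frac1u+\varepsilon(u),\qquad \varepsilon(u)=\frac1{\sqrt q}\sum_{y\sim o}\Big(N^{u/\sqrt q}(o,y)-\frac u{\sqrt q}\Big). \tag{11}$$

The function $\varepsilon$ is holomorphic for $|u|<2^{1/4}=1.189\ldots$, and

$$\varepsilon=O(\eta),\qquad\text{where }\eta=\sqrt q\,\delta .$$

It is real on the real axis, since $u$ is real when $z$ is large and real. We solve (11) by studying the zeros of

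$$p_w(u)=u^2-wu+1+u\,\varepsilon(u).$$

For $r>1$, let $E_r$ be the open region bounded by the ellipse $\{u+1/u:|u|=r\}$.

**Near the spectrum.** For $w\in E_{1.1}$, both roots of $u^2-wu+1$ have modulus less than $1.1$. By Rouché's theorem, $p_w$ has exactly two zeros in $|u|<1.15$.

Their sum $S(w)$ and product $P(w)$ can be computed by contour integrals over $|u|=1.15$. Hence $S$ and $P$ are holomorphic in $E_{1.1}$, real on the real axis, and satisfy

$$S=w+O(\eta),\qquad P=1+O(\eta).$$

The discriminant $S^2-4P=w^2-4+O(\eta)$ has exactly two zeros in $E_{1.08}$. They are simple, with $a'=-2+O(\eta)$ and $b'=2+O(\eta)$, and they are real by symmetry. By the maximum principle, on $E_{1.08}$ we can write

$$S^2-4P=(w-a')(w-b')\,H(w)^2,$$

where $H=1+O(\eta)$ is holomorphic. Define

$$u(w)=\tfrac12\Big(S(w)-H(w)\sqrt{(w-a')(w-b')}\Big),\qquad w\in E_{1.08}\setminus[a',b'], \tag{12}$$

using the branch of the root that is asymptotic to $w$ at infinity. This is a zero of $p_w$.

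**Away from the spectrum.** For $w\notin\overline{E_{1.04}}$, Rouché's theorem on $|u|=1$ shows that $p_w$ has exactly one zero in the unit disc. This zero is holomorphic in $w$, and for large $w$ it is the value of $u$ in (11).

On $E_{1.08}\setminus\overline{E_{1.04}}$ it agrees with (12). Indeed, there (12) is within $O(\eta)$ of the root of $u^2-wu+1$ that has modulus less than $1/1.04$.

**The density.** We have extended $u(w)$ holomorphically to $\mathbb C\setminus[a',b']$, with $|u|<1.15<\sqrt q$. Therefore

$$g(\sqrt q\,w)=\kappa\big(u(w)/\sqrt q\big)$$

is holomorphic and bounded on that domain. Since $g$ is the Stieltjes transform of the spectral measure of $A$ at $o$, this measure is absolutely continuous and supported on $\sqrt q\,[a',b']$.

For $w\in(a',b')$, the boundary values of (12) from below and from above are the two zeros $u_+$ and $u_-$ of $p_w$. They satisfy

$$u_+-u_-=iH\sqrt{(w-a')(b'-w)}.$$

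Put $\zeta_\pm=u_\pm/\sqrt q$. Then

$$\kappa(\zeta_+)-\kappa(\zeta_-)=\frac{(\zeta_+-\zeta_-)(1+\zeta_+\zeta_-)}{(1+\zeta_+\zeta_-)^2-(\zeta_++\zeta_-)^2}.$$

By Stieltjes inversion, the density at $z=\sqrt q\,w$ is

$$\frac{H\sqrt{(w-a')(b'-w)}}{2\pi\sqrt q}\cdot\frac{1+P/q}{(1+P/q)^2-S^2/q}. \tag{13}$$

On $[a',b']$ the last denominator is at least $(1-1/q)^2-O(\eta)\ge1/5$. So replacing $H,P,S$ by $1,1,w$ changes (13) by a real analytic factor $1+O(\eta)$. After this replacement, the second fraction equals $dq/(d^2-z^2)$.

Substituting $t=z/d$ gives (1), with

$$a=\frac{\sqrt q\,a'}{d},\qquad b=\frac{\sqrt q\,b'}{d}.$$

All three error terms are $O(\eta)$, which is at most $q^{-L/20}$ for large $L$.

By transitivity, the indicator of every vertex has this same spectral measure. These vectors span a dense subspace of $\ell^2(G)$. Hence the spectrum of $M$ is $[a,b]$ and is purely absolutely continuous. ∎

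Theorem 1 follows from Theorem 5 and Proposition 6 by taking $\lambda$ small enough that $\lfloor\ell/10\rfloor\ge L_0$.

## References

[1] M. Abért, Y. Glasner and B. Virág, The measurable Kesten theorem, *Ann. Probab.* 44 (2016); arXiv:1111.2080.

[2] G. Arzhantseva and D. Osajda, Infinitely presented small cancellation groups have the Haagerup property, *J. Topol. Anal.* 7 (2015).

[4] C. Bordenave, Logarithmic regularity of spectral measures on infinite graphs, arXiv:2606.03006.

[5] C. Bordenave, A. Sen and B. Virág, Mean quantum percolation, *J. Eur. Math. Soc.* 19 (2017).

[6] C. Earle and R. Hamilton, A fixed point theorem for holomorphic mappings, *Proc. Sympos. Pure Math.* 16 (1970).

[7] S. Gouëzel, Local limit theorem for symmetric random walks in Gromov-hyperbolic groups, *J. Amer. Math. Soc.* 27 (2014).

[8] S. Gouëzel and S. Lalley, Random walks on co-compact Fuchsian groups, *Ann. Sci. Éc. Norm. Supér.* 46 (2013).

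[9] R. Grigorchuk and A. Żuk, The lamplighter group as a group generated by a 2-state automaton, and its spectrum, *Geom. Dedicata* 87 (2001).

[10] M. Keller, D. Lenz and S. Warzel, On the spectral theory of trees with finite cone type, *Israel J. Math.* 194 (2013).

[11] H. Kesten, Symmetric random walks on groups, *Trans. Amer. Math. Soc.* 92 (1959).

[12] R. Lyndon and P. Schupp, *Combinatorial Group Theory*, Springer, 1977.

[13] J. McCammond and D. Wise, Fans and ladders in small cancellation theory, *Proc. London Math. Soc.* 84 (2002).

[14] Y. Ollivier, *A January 2005 Invitation to Random Groups*, Ensaios Matemáticos 10, 2005.

[15] Y. Ollivier and D. Wise, Cubulating random groups at density less than 1/6, *Trans. Amer. Math. Soc.* 363 (2011).

[16] J.-P. Serre, Répartition asymptotique des valeurs propres de l'opérateur de Hecke $T_p$, *J. Amer. Math. Soc.* 10 (1997).

[17] D. Wise, Cubulating small cancellation groups, *Geom. Funct. Anal.* 14 (2004).

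[18] W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge University Press, 2000.
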